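\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ns}{\mathrm{ns}}
\newcommand{\LL}{\mathcal L}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Residue fields of points of small degree\\ on non-split Cartan modular curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Fix an imaginary quadratic field $k$. We prove that, for large primes $N$, a point of $X_\ns^+(N)$ whose residue field contains $k$ has degree greater than $N^{1/2-\eps}$. This settles the non-split Cartan case of Serre's uniformity question for all elliptic curves over $K=\Q(j)\supset k$, with the bound $N\ll[K:\Q]^{2+\eps}$. In bounded degree we also exclude several non-abelian subfields. For example, for a fixed quartic CM field $K$ and large $N$, every point of $X_\ns^+(N)(K)$ is defined over the real quadratic subfield of $K$.
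\end{abstract}

\section{Introduction}

Let $N\ge13$ be prime, and let $X_\ns^+(N)$ be the modular curve of the normalizer of a non-split Cartan subgroup modulo $N$. Hashimoto, Lido, Lombardo, Mascot and Parent \cite{HLLMP} compute rational points on this curve from its moduli interpretation, one level at a time. For $N=13$ they recover the theorem of \cite{BDMTV} that there are only seven, all CM. Here we also work without equations, but we treat all large levels at once, and points whose degree grows with the level.

\begin{theorem}\label{thm:A}
Let $k$ be an imaginary quadratic field and let $\eps>0$. For every prime $N>N_0(k,\eps)$, every $P\in X_\ns^+(N)(\overline\Q)$ with $k\subset\Q(P)$ satisfies
\[ [\Q(P):\Q]>N^{1/2-\eps}. \]
\end{theorem}

In bounded degree we can also treat fields $k$ that no Dirichlet character detects.

\begin{theorem}\label{thm:B}
Let $k$ be one of the following:
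\begin{itemize}
\item[(a)] a non-Galois quartic field with a quadratic subfield, either CM or totally real;
\item[(b)] a Galois extension of $\Q$ with quaternion group of order $8$;
\item[(c)] a cyclic extension of $\Q$ of degree at least $3$.
\end{itemize}
For every $d$ and every prime $N>N_0(k,d)$, no point of $X_\ns^+(N)$ of degree at most $d$ has residue field containing $k$. The same holds for
\begin{itemize}
\item[(d)] a non-Galois totally real cubic field $k$,
\end{itemize}
for those $N>N_0(k,d)$ such that every newform in $S_2(\Gamma_0(N^2))$ with root number $-1$ has analytic rank one.
\end{theorem}

The condition in (d) is the analytic form of the hypothesis $r=g$ of \cite{HLLMP}. All other cases are unconditional.

The background is Serre's question \cite{Serre}: is the mod $N$ representation of a non-CM elliptic curve over $K$ surjective once $N$ is large in terms of $K$? By Theorem~\ref{thm:A}, if $K=\Q(j(E))$ contains $k$ and the image normalizes a non-split Cartan subgroup, then $N\ll_{k,\eps}[K:\Q]^{2+\eps}$. Nothing else is assumed about $E$ or $K$.

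The statement one would most like is that all points of bounded degree are CM for large $N$. We do not prove it, and we obtain nothing new about $X_\ns^+(N)(\Q)$. Our method needs a twist of the Jacobian with root number $+1$, and rational points do not supply one.

\subsubsection*{Relation to other recent work}

Quadratic Chabauty gives a finite set at each level \cite{DLF}, and has recently been carried out without equations in level $121$ \cite{Jaswal}. Quadratic points on $X_\ns(13)$ are determined in \cite{MR}. Ellenberg \cite{Ell} introduced rank zero quadratic twists in the non-split Cartan case. Le Fourn \cite{LF} used them to prove uniformity for strict $\Q$-curves over a fixed imaginary quadratic field. Our theorems need no isogeny between conjugates and do not fix the field.

Turcas \cite{Turcas} deduces uniformity in every bounded degree from the Bombieri--Lang conjecture. He also reports an announcement by Alp\"oge, with proofs omitted, of the bound $N\ll[K:\Q]^4$ for all non-CM curves. That bound would imply the non-CM part of Theorem~\ref{thm:B}, but not Theorem~\ref{thm:A}. We do not use it.

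Parent \cite{Parent} combined a rank zero quotient with Mumford's gap principle \cite{Mum} to bound heights of quadratic points on $X_0(p)$. Comparing such a height bound with an isogeny estimate is the strategy of Bilu and Parent \cite{BP}. We follow both ideas.

\subsubsection*{Structure of this article}

Section~\ref{sec:def} collects definitions and quoted results, and Section~\ref{sec:over} sets up the argument. Sections~\ref{sec:int} and~\ref{sec:hecke} estimate N\'eron--Tate pairings. Theorem~\ref{thm:A} is proved in Section~\ref{sec:A} and Theorem~\ref{thm:B} in Section~\ref{sec:B}. Section~\ref{sec:ex} treats quartic fields as an example.

\subsection{Notation}
\begin{itemize}
\item $N$ is a large prime, $\LL=\log N$, and $\ell$ is a prime.
\item $\sigma_i(n)=\sum_{e\mid n}e^i$, and $c_t(n)$ is the Ramanujan sum.
\item $h(x)$ is the absolute logarithmic Weil height of $j(x)$.
\item $C$ and $c$ are positive constants that may change from line to line. All constants may depend on $k$ and $\eps$, and in Section~\ref{sec:B} on $d$, but never on $N$ or on the point.
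\end{itemize}

\section{Basic definitions}\label{sec:def}

\subsection{Curves and Hecke orbits}

Put $X=X_\ns(N)$. Its non-cuspidal points are pairs $(E,\phi)$, where $\phi\in\operatorname{End}(E[N])$ has square equal to a fixed non-square scalar. The involution $w\colon\phi\mapsto-\phi$ has quotient $X^+=X_\ns^+(N)$. The map $j$ on $X$ has degree $\mu=N(N-1)$ and ramification index $N$ at every cusp. Let $R$ be the divisor of points of $X$ above $0$ and $1728$ at which $j$ is unramified. It has degree at most $4$.

For $N\nmid n$, the correspondence $T_n$ sums over the quotients by subgroups of order $n$. For $N\mid n$ we put $T_n=0$. By the behaviour of the Faltings height under isogeny,
\begin{equation}\label{eq:isog}
h(z)\ll h(y)+\log 2n\qquad(z\in T_ny).
\end{equation}

For a non-CM point $y$, the points occurring in the divisors $T_ny$ form its \emph{Hecke orbit}. It is the restricted product over $\ell\ne N$ of the vertex sets of $(\ell+1)$-regular trees. For $z$ in this orbit, let $m(y,z)=\prod_\ell\ell^{\operatorname{dist}_\ell(y,z)}$ be the degree of the cyclic isogeny from $y$ to $z$. Otherwise put $m(y,z)=\infty$. For $N\nmid n$, the divisor $T_ny$ is the sum of the $z$ for which $n/m(y,z)$ is the square of an integer, each taken once.

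\subsection{The height pairing and the functional equation}

Give $V=\operatorname{Jac}(X)(\overline\Q)\otimes\C$ the positive definite N\'eron--Tate pairing. We identify $x\in X(\overline\Q)$ with the class of $x$ minus a cusp. By Manin--Drinfeld the choice of cusp does not matter, and every fibre of $j$ sums to zero. We identify a point of $X^+$ with its pullback $x+wx$.

Chen's isogeny \cite{Chen,dSE} gives a Galois-stable orthogonal decomposition $V=\bigoplus_fV_f$ over the newforms $f\in S_2(\Gamma_0(N^2))$. On $V_f$, the operator $T_n$ acts by $a_n(f)$ and $w$ acts by the Fricke eigenvalue $w_f$. Points of $X^+$ have components only where $w_f=1$.

\begin{lemma}\label{lem:rel}
If $N\nmid t$ and $YY'=(tN/2\pi)^2$ with $Y>0$, then on $V$
\[
\frac1Y\sum_nc_t(n)e^{-n/Y}T_n+\frac w{Y'}\sum_nc_t(n)e^{-n/Y'}T_n=0 .
\]
\end{lemma}
\begin{proof}
If $aa'N^2\equiv-1\pmod t$, modularity gives
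\[
f(a/t+iy)=-w_f(tNy)^{-2}f\bigl(a'/t+i/(t^2N^2y)\bigr).
\]
Take $2\pi y=1/Y$ and sum over $a$.
\end{proof}

Put $\theta(u)=\sum_{i\ge1,\,N\nmid i}e^{-ui^2}$. Then $\theta(u)\asymp u^{-1/2}$ for $u\le1$ and $\theta(u)\asymp e^{-u}$ for $u\ge1$. For a non-CM point $y$,
\begin{equation}\label{eq:theta}
\sum_ne^{-n/Y}T_ny=\sum_z\theta\bigl(m(y,z)/Y\bigr)\,z .
\end{equation}

\subsection{Twists of rank zero}

To each $k$ in the two theorems we attach an irreducible constituent $\tau$ of $\operatorname{Ind}_k^\Q1$, of conductor $q$. If $k$ is cyclic, $\tau=\chi$ is a faithful character of its Galois group. In cases (a), (b), (d), $\tau$ is the two-dimensional constituent. It is self-dual and even, with image $D_4$, $Q_8$, $S_3$ respectively.

\begin{prop}\label{prop:rank}
If $w_f=1$ and $L(f\otimes\tau,1)\ne0$, then $\tau$ does not occur in $V_f$. In case (d) we assume also $L'(f,1)\neq0$.
\end{prop}
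\begin{proof}
For characters this is Kato's theorem \cite[Theorem 14.2]{Kato}.

In cases (a) and (b) there are a real quadratic or biquadratic field $F$ and a quadratic character $\eta$ of $F$ such that $\operatorname{Ind}_F^\Q\eta$ is $\tau$ or $\tau^{\oplus2}$. The twisted base change $g=f_F\otimes\eta$ has parallel weight two, trivial central character and $L(g,1)\ne0$. For such a form, Nekov\'a\v r \cite[Theorem B]{Nek} proves that the Bloch--Kato Selmer group of $V_{\mathfrak p}(g)(1)$ over $F$ vanishes for a suitable prime $\mathfrak p$. (If $f$ has CM, one takes a prime split in its CM field.) So $\eta$ does not occur in $V_f$, and neither does $\tau$.

In case (d), the base change of $f$ to $k$ exists \cite{JPSS} and has analytic rank one. Over a totally real field of odd degree, analytic rank one implies rank one over the Hecke field \cite[Theorem A]{Zhang}. So the invariants of $V_f$ over $k$ and over $\Q$ both have dimension one, which excludes $\tau$.
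\end{proof}

\section{Overview of the method}\label{sec:over}

Suppose that $P\in X^+(\overline\Q)$ has degree $d\le N^{1/2-\eps}$ and that $k\subset\Q(P)$. For Theorem~\ref{thm:B} we take $\eps=1/4$. Let $\Omega$ be the set of conjugates of $P$, and put $h=h(P)$.

\begin{lemma}\label{lem:red}
For large $N$, the point $P$ is neither a cusp nor CM, and $h\gg N^\eps$.
\end{lemma}
\begin{proof}
The cusps have degree $(N-1)/2>d$.

Suppose that two points of $\Omega$ have the same $j$-invariant. Over a field of degree $O(d^2)$, the projective Galois image of the corresponding curve then normalizes two different non-split Cartan subgroups. It therefore has exponent at most $2$. But inertia at $N$ contains an element of projective order $\gg N/d^2$, see \cite[\S1]{Serre} and \cite[p.~36]{Mazur}. Hence $\Q(P)=\Q(j(P))$.

If $P$ were CM, this field would be, up to conjugacy, the fixed field of complex conjugation in a generalized dihedral extension. Every constituent of $\C^\Omega$ would then be a real even character or an odd two-dimensional representation. But $\tau$ occurs in $\C^\Omega$ and is of neither kind.

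Finally, if a non-CM curve over a field of degree $d$ has mod $N$ image in the normalizer of a Cartan subgroup, then $N\ll d^2(h+\log2d)^2$ by \cite[Theorem 5.2]{LF}.
\end{proof}

Choose a non-zero $D$ in the $\tau$-isotypic part of $\C^\Omega$, and view it in $V$. By Proposition~\ref{prop:rank},
\begin{equation}\label{eq:van}
L(f\otimes\tau,1)\,D_f=0\qquad\text{for every }f .
\end{equation}
Expanding the $L$-value as a series turns this into a linear relation among Hecke translates of the conjugates of $P$. We show that no such relation can hold. The reason is that each translate has large norm, while two distinct points pair to at most a tiny positive number. Lemma~\ref{lem:rel} with $t=1$ is a relation with \emph{positive} coefficients, and it controls the negative pairings.

\section{Non-split Cartan curves over the integers}\label{sec:int}

\subsection{Green functions}

At a place $v$ we work on the complex or Berkovich analytic curve \cite{Thu}, with $dd^c\log|F|=\delta_{\operatorname{div}F}$. Let $\nu_0$ be the uniform measure on $|j|=1$ if $v$ is archimedean, and the Dirac mass at the Gauss point otherwise.

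On a connected cover $X'$ of the $j$-line of degree $\mu'$, put $\nu=j^*\nu_0/\mu'$. Let $g_v(x,y)$ be the symmetric function with $dd^cg_v(\cdot,y)=\nu-\delta_y$ and $\int g_v(\cdot,y)\,d\nu=0$. The Green function of a quotient curve is obtained by summing $g_v$ over a fibre. On the $j$-line it is $-\log|a-b|+\log^+|a|+\log^+|b|$.

Let $G$ be the sum of the $g_v$ on $X$, with the weights of the absolute height. On disjoint divisors of degree zero, the N\'eron--Tate pairing is $-G$. Apply this to $x-j^*(a)/\mu$ and $y-j^*(b)/\mu$ for general $a,b$. We get
\begin{equation}\label{eq:neron}
\ip xy=\frac{h(x)+h(y)}\mu-G(x,y)\qquad(x\ne y).
\end{equation}

\begin{lemma}\label{lem:green}
On $X$ we have $g_v\ge-\epsilon_v$, where $\epsilon_v=0$ for $v\nmid N\infty$ and $\epsilon_v=C\LL/\mu$ otherwise. Consequently, for distinct points of $X$, or distinct non-CM points of $X^+$,
\begin{equation}\label{eq:mum}
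\ip xy\le CN^{-2}\bigl(h(x)+h(y)+\LL\bigr).
\end{equation}
\end{lemma}
\begin{proof}
It suffices to prove the bound on a cover $X'$ of $X$, with $\mu'$ in place of $\mu$. By the minimum principle in each variable, we may assume that $x$ and $y$ lie in the support of $\nu$.

If $v\nmid N\infty$, take $X'=X(N)$. It has a smooth model finite over the $j$-line. So $\nu$ is a Dirac mass at a point $\eta$, and $g_v(\eta,\eta)=0$.

If $v\mid N$, take $X'=X(3N)$ and its regular model over $\Z_N^{\rm unr}[\zeta_N]$. The special fibre is reduced, with $N+1$ components $C_i$. Any two meet transversally, exactly at the $N-1$ supersingular points \cite[13.7, 13.8]{KM}. The measure $\nu$ is uniform on the corresponding points $\eta_i$. The model function $F_i\ge0$ of $C_i$ satisfies
\[
F_i(\eta_{i'})=\delta_{ii'}\frac{\LL}{N-1},\qquad
dd^cF_i=\sum_{i'}(C_i\cdot C_{i'})\delta_{\eta_{i'}}=(N^2-1)(\nu-\delta_{\eta_i}).
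\]
Hence $g_v(\cdot,\eta_i)=(F_i-\int F_i\,d\nu)/(N^2-1)\ge-\LL/(N^2-1)^2$, while $\mu'\asymp N^3$.

If $v\mid\infty$, take $X'=X(N)$, with hyperbolic area $\mathcal A\asymp\mu'$ and heat kernel $K_t$. The hyperbolic Green function is $2\pi\int_0^\infty(K_t-\mathcal A^{-1})\,dt$. Both $\nu$ and the hyperbolic measure come from level one. So on the support of $\nu$ this function differs from $g_v$ by $O(1/\mu')$. There we also have $K_1(x,x)\ll1$, by comparison with level one. Selberg's bound $\lambda_1\ge3/16$ then gives $|K_t(x,y)-\mathcal A^{-1}|\ll e^{-3t/16}$ for $t\ge1$. Use this for $t\ge20\LL$, and use $K_t\ge0$ for smaller $t$.

Now \eqref{eq:mum} follows from \eqref{eq:neron}.
\end{proof}

\subsection{Ramification and self-intersection}

For $a=0,1728,\infty$, put $s_a=j,\ j-1728,\ 1/j$ and $e_a=3,2,N$ respectively.

\begin{lemma}\label{lem:disc}
There are $r_v\in(0,1]$, with $r_v=1$ for $v\nmid6N\infty$ and $\log(1/r_v)\ll\LL$, with the following properties. The three discs $|s_a|<r_v$ are disjoint and avoid the support of $\nu_0$. Each component of their preimage in $X$ is a disc $|t|<1$ on which $|s_a|=r_v|t|^e$, with $e\in\{1,e_a\}$. The fibres of $j$ on it are the orbits of $t\mapsto\zeta t$, where $\zeta^e=1$.
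\end{lemma}
\begin{proof}
At infinity take $r_v=1/2$. For finite $v$ and $a=\infty$, use the Tate curve.

For finite $v$ and $a=0$ or $1728$, consider the family $E_u$ given by $y^2=x^3+ux+1$ or $y^2=x^3+x+u$. There is a disc $|u|<|u_0|$, independent of $N$ and with $u_0=1$ if $v\nmid6$, on which two things hold. First, $u\mapsto j(E_u)$ is the quotient by the $e_a$-th roots of unity, onto a disc around $a$. Second, after a constant change of coordinates, $E_u$ is an elliptic curve over $\mathcal O[[u/u_0]]$, where $\mathcal O$ is a sufficiently large ring of local integers.

Extend an $N$-torsion point of $E_0$ to a section $Q$, and put $u=u_0N^2u'$. The formal parameter of $[N]Q$ lies in $N^2u'\mathcal O[[u']]$. In the formal group, $[N](NZ)=N^2(Z+\cdots)$ with integral coefficients. So $Q$ can be corrected to an $N$-torsion section over $|u'|<1$.

Thus this smaller disc lifts to $X$ through every point above $a$. Each component of the preimage is therefore an intermediate quotient of a cyclic cover of discs of prime degree $e_a$. Finally, shrink the three radii to a common one.
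\end{proof}

\begin{lemma}\label{lem:self}
If $x\in X(\overline\Q)$ and $j(x)\ne0,1728,\infty$, then
\[ \ip xx+G(x,R)\ge\Bigl(\frac16-\frac1N\Bigr)h(x)-C\LL. \]
\end{lemma}
\begin{proof}
Let $\gamma$ be the Green function of the unit disc. On a disc of Lemma~\ref{lem:disc}, the minimum principle gives $g_v(x,y)\ge\gamma(t(x),t(y))-\epsilon_v$. Also $\gamma(t,0)=-\log|t|$, and a direct computation gives
\[
\sum_{\zeta^e=1,\ \zeta\ne1}\gamma(t,\zeta t)\ge-(e-1)\log|t|-\log^+|e|_v .
\]
If $e=1$, the centre of the disc belongs to $R$. So, writing $F=j^*(j(x))-x$, we have at every place
\[
g_v(x,F+R)\ge\sum_a\Bigl(1-\frac1{e_a}\Bigr)\log^+\frac{r_v}{|s_a(x)|_v}-(\mu+4)\epsilon_v-\log^+|N|_v .
\]
Summing over $v$ gives $G(x,F+R)\ge(13/6-1/N)h(x)-C\LL$. By \eqref{eq:neron}, $\ip xx=-\ip xF\ge G(x,F)-2h(x)$.
\end{proof}

\section{Heights along Hecke orbits}\label{sec:hecke}

\subsection{The norm of a point}

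\begin{prop}\label{prop:norm}
For large $N$, every non-CM point $Q$ of $X^+$ with $h(Q)\ge C\LL$ satisfies $\ip QQ\gg h(Q)$.
\end{prop}
\begin{proof}
Write $Q=x+wx$, and let $y$ be either $wx$ or a point of $R$. Then $x$ occurs in no $T_ny$. In the first case this is because the endomorphisms of $E$ are scalars, and in the second because $y$ is CM. By \eqref{eq:isog} and \eqref{eq:mum}, with $p(n)=CN^{-2}\sigma_1(n)(h(x)+\log n)$,
\[
\ip x{T_ny}\le p(n),\qquad \ip x{T_nwy}\le p(n)+\ip xx\mathbf 1_{x\in T_nwy}.
\]
The last term occurs only if $y=wx$ and $n$ is a square. If $n$ is a square prime to $N$, then $y\in T_ny$, so that also $\ip x{T_ny}\le p(n)+\ip xy$. Insert these bounds in Lemma~\ref{lem:rel}, with $t=1$ and $1\le Y\le Y'$. This gives
\[
-\ip xy\le C\sqrt Y\Bigl(\frac{Y'h(x)}{N^2}+\mathbf 1_{y=wx}\frac{\ip xx}{\sqrt{Y'}}\Bigr).
\]
For $y\in R$ take $Y=Y'$. By \eqref{eq:neron} we get $G(x,R)\le CN^{-1/2}h(x)$, so Lemma~\ref{lem:self} gives $\ip xx\ge h(x)/7$. For $y=wx$ take $Y=N^{2/3}$. We get $\ip x{wx}\ge-CN^{-1/3}\ip xx$, and the proposition follows.
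\end{proof}

\subsection{Gram matrices}

From now on we work on $X^+$, in the union of the Hecke orbits of the points of $\Omega$. Put $m(x,\Omega)=\min_{y\in\Omega}m(x,y)$. If $m(x,\Omega)\le N$, then $h(x)\asymp h$ by Lemma~\ref{lem:red} and \eqref{eq:isog}. For such $x$, and $z\neq x$, define
\[
W_x=\frac{\ip xx}h\gg1,\qquad I(x,z)=\frac{\max(0,-\ip xz)}h,\qquad
A\psi(x)=W_x\psi(x)-\sum_{z\ne x}I(x,z)\psi(z).
\]
Call a function $\psi$ \emph{null} if $\sum_z\psi(z)z=0$. All our functions decay exponentially in $m(z,\Omega)$, so the sums converge. For null $\psi$, inequality \eqref{eq:mum} gives
\begin{equation}\label{eq:null}
|A\psi(x)|\ll N^{-2}\sum_z|\psi(z)|\Bigl(1+\frac{\log m(z,\Omega)}\LL\Bigr).
\end{equation}

Let $Y_0=qN/2\pi$ and put
\[
\varphi(m)=\frac{\theta(m/Y_0)+q^2\theta(q^2m/Y_0)}{\theta(1/Y_0)+q^2\theta(q^2/Y_0)},\qquad \varphi_y(z)=\varphi(m(y,z)).
\]
For large $N$ we have
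\begin{equation}\label{eq:phi}
\varphi(1)=1,\qquad\varphi(m)\le\tfrac34\quad(m\ge2),\qquad m^{-1/2}e^{-m/Y_0}\ll\varphi(m)\ll m^{-1/2}.
\end{equation}
By Lemma~\ref{lem:rel} and \eqref{eq:theta}, the function $\varphi_y$ is null. If $m(y,\Omega)\le N$, the sum in \eqref{eq:null} is $O(N^{3/2})$ for $\psi=\varphi_y$. Hence
\begin{equation}\label{eq:Aphi}
A\varphi_y(x)=O(N^{-1/2}).
\end{equation}

For a finite set $S$, let $A_S$ be the submatrix of $A$ indexed by $S$. We write $(\cdot,\cdot)$ for the standard inner product of functions.

\begin{prop}\label{prop:gap}
Let $S$ be a finite set of points with $m(x,\Omega)\le N$, and put $B_S=\max_{x\in S}\sum_{y\in S}\varphi_y(x)$. If $|S|B_S\le c\sqrt N$, then for all $e\in\C^S$
\[ (e,A_Se)\gg B_S^{-1}\sum_xW_x|e(x)|^2 . \]
\end{prop}
\begin{proof}
Since $(e,A_Se)\ge(|e|,A_S|e|)$, we may assume $e\ge0$. For $\psi>0$, expanding the squares gives the classical ground state identity
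\[
(e,A_Se)=\sum_xe(x)^2\frac{A_S\psi(x)}{\psi(x)}
+\sum_{\{x,z\}\subset S}I(x,z)\Bigl(e(x)\sqrt{\tfrac{\psi(z)}{\psi(x)}}-e(z)\sqrt{\tfrac{\psi(x)}{\psi(z)}}\Bigr)^2 .
\]
Put $\rho=1/(100B_S)$. Let $\xi_y\in\{0,1\}$ be independent random variables of mean $\rho$, and take $\psi=\sum_{y\in S}(\rho+\xi_y)\varphi_y$. On $S$ we have $\psi\ge\rho$ and $A_S\varphi_y\ge A\varphi_y$. By \eqref{eq:Aphi}, the first sum has expectation at least $-C|S|N^{-1/2}(e,e)$.

Consider a pair with $e(z)\ge e(x)$. Apart from the terms in $\xi_x$ and $\xi_z$, the quantity $\psi(x)+\psi(z)$ has expectation at most $4\rho B_S=1/25$. So with probability $\gg\rho$ this remainder is at most $1/10$, while $\xi_x=1$ and $\xi_z=0$. In that event $\psi(z)/\psi(x)\le17/20$, and the square in the second sum is $\gg e(x)e(z)$. Taking expectations,
\[
(e,A_Se)+C|S|N^{-1/2}(e,e)\ge c\rho\sum_{x\ne z}I(x,z)e(x)e(z)
=c\rho\Bigl(\sum_xW_xe(x)^2-(e,A_Se)\Bigr).
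\]
Since $W_x\gg1$, the result follows.
\end{proof}

\section{Points of large degree}\label{sec:A}

Some conjugates of $P$ may be isogenous to each other. Two lemmas on products of trees deal with this. The first is an analogue, for group orbits, of the bounds for G\'al's gcd sums.

\begin{lemma}\label{lem:rows}
For every $\delta>0$ we have $B:=\max_{x\in\Omega}\sum_{y\in\Omega}m(x,y)^{-1/2}\ll_\delta d^\delta$.
\end{lemma}
\begin{proof}
Let $\Omega_x$ be the part of $\Omega$ in the Hecke orbit of $x$. The Galois stabilizer of this Hecke orbit acts transitively on $\Omega_x$, and acts by isometries on each tree. So the projection of $\Omega_x$ to the tree at $\ell$ lies on a sphere, centred at a vertex or at the midpoint of an edge. On this sphere, at most $\ell^{i/2}$ points are at distance $i$ from $x_\ell$. For any $n$ of its points, the sum of $\ell^{-\operatorname{dist}(x_\ell,\cdot)/2}$ is therefore at most $1$ if $n=1$. If $n\geq 2$ it is at most
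\[
1+\sum_{i\ge1}\min(1,n\ell^{-i/2})\le1+C\frac{\log n}{\log\ell}.
\]
Choose the coordinates of $y\in\Omega_x$ one prime at a time. By transitivity, the number $n_\ell$ of choices at $\ell$ does not depend on the earlier choices, and $\prod n_\ell=|\Omega_x|\le d$. Hence the sum is at most $\prod_\ell(1+C\log n_\ell/\log\ell)$. Each factor is $O_\delta(n_\ell^\delta)$, and is at most $n_\ell^\delta$ once $\log\ell\ge C/\delta$.
\end{proof}

Now let $k$ be imaginary quadratic, with character $\chi$. We may take $D\colon\Omega\to\{\pm1\}$. Put $K(x,y)=\chi(m)/m$ with $m=m(x,y)$, and $K(x,y)=0$ if $m=\infty$.

\begin{lemma}\label{lem:pos}
We have $\sum_{x,y\in\Omega}D(x)D(y)K(x,y)\gg dB^{-1}(\log3d)^{-2}$.
\end{lemma}
\begin{proof}
In each Hecke orbit, enlarge $\Omega$ to the product of the convex hulls of its projections, and extend $D$ by zero. On this finite product, $K$ is the tensor product of the kernels $t^{\operatorname{dist}}$ with $t=\chi(\ell)/\ell$.

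On a finite tree, the kernel $t^{\operatorname{dist}}$ is positive definite for $|t|<1$. Its inverse has diagonal entries $1+t^2\deg(x)/(1-t^2)$, entries $-t/(1-t^2)$ on edges, and zeros elsewhere. In our hulls $\deg(x)\le\min(\ell+1,d)$. Therefore
\[
|K^{-1}(x,y)|\le\frac1{m(x,y)}\prod_\ell\Bigl(1+\frac{2\min(\ell+1,d)}{\ell^2}\Bigr)\ll\frac{(\log3d)^2}{m(x,y)} .
\]
So $(D,K^{-1}D)\ll dB(\log3d)^2$. By Cauchy--Schwarz, $(D,KD)(D,K^{-1}D)\ge d^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
If $w_f=1$, then $f\otimes\chi$ has level $q^2N^2$ and root number $+1$. Hence
\[ L(f\otimes\chi,1)=2\sum_n\chi(n)a_n(f)n^{-1}e^{-n/Y_0}. \]
By \eqref{eq:van}, the following function is null:
\[
\psi(z)=\sum_{y\in\Omega}D(y)K(y,z)\sum_{(i,qN)=1}i^{-2}e^{-i^2m(y,z)/Y_0}.
\]
The inner sum is $\sum_{(i,qN)=1}i^{-2}+O(\sqrt{m(y,z)/N})$. Lemmas~\ref{lem:rows} and~\ref{lem:pos} therefore give
\begin{equation}\label{eq:lower}
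\frac1d\sum_{x\in\Omega}|\psi(x)|\ge\frac1d\sum_{x\in\Omega}D(x)\psi(x)\ge\frac c{B\LL^2}-\frac{CB}{\sqrt N}\ge N^{-o(1)} .
\end{equation}

We contradict this by a maximum principle. Put $u=\sum_{y\in\Omega}\varphi_y$, $Z=N^{\eps/8}$ and $S=\{x:m(x,\Omega)\le Z\}$. There are $O(Z^2)$ points $y$ with $m(y_0,y)\le Z$ for a given $y_0$, and $m$ is submultiplicative. Hence $|S|\ll dZ^2$ and $B_S\ll BZ^3$. So Proposition~\ref{prop:gap} applies to $S$.

By \eqref{eq:phi}, we have $|\psi|\ll u$ everywhere, and $|\psi|\le\eta u$ outside $S$ with $\eta=CZ^{-1/2}$. Let $v=\eta u\pm\psi$. This function is null, and non-negative outside $S$. By \eqref{eq:null}, on $S$ we have
\[ A_Sv\ge Av\ge-CdN^{-1/2}. \]
Write $v|_S=v^+-v^-$ in positive and negative parts. These have disjoint supports, so $(v^-,A_Sv^+)\le0$. Thus
\[
B_S^{-1}\|v^-\|_2^2\ll(v^-,A_Sv^-)\le-(v^-,A_Sv)\ll dN^{-1/2}|S|^{1/2}\|v^-\|_2 .
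\]
This gives $d^{-1/2}\|v^-\|_2\ll BZ^4N^{-\eps}=BN^{-\eps/2}$ for both signs. Since $u\ll B$ on $\Omega$,
\[
\frac1d\sum_{x\in\Omega}|\psi(x)|\ll B\bigl(Z^{-1/2}+N^{-\eps/2}\bigr)\le N^{-\eps/16+o(1)} .
\]
This contradicts \eqref{eq:lower} for large $N$.
\end{proof}

\section{Points of bounded degree}\label{sec:B}

In this section $d$ is bounded. For two-dimensional $\tau$, the series for $L(f\otimes\tau,1)$ has length about $N^2$. At that length the error in \eqref{eq:mum} is as large as the main term. A sieve will save the power of $\LL$ that we need.

\subsection{Sums of height pairings}

Let $x\in\Omega$, and let $y$ be a point with $m(y,\Omega)$ bounded. Constants may depend on this bound. Put $a(n)=\ip x{T_ny}/\ip xx$. By \eqref{eq:mum} and Proposition~\ref{prop:norm}, the positive terms $\ip xz/\ip xx$ with $z\in T_ny$ have sum at most
\[ p(n)=\mathbf 1_{x\in T_ny}+CN^{-2}\sigma_1(n)(1+\log n/\LL). \]
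In particular $|a(n)|\le2p(n)-a(n)$.

\begin{lemma}\label{lem:L1}
For all $Y>0$ we have $\sum_n|a(n)|e^{-n/Y}\ll\sqrt Y(1+Y/N)(1+Y/N^2)$.
\end{lemma}
\begin{proof}
We have $\sum p(n)e^{-n/Y}\ll\sqrt Y+Y^2N^{-2}(1+\log^+Y/\LL)$. Put $Y_1=N/2\pi$. For $Y\ge Y_1$, Lemma~\ref{lem:rel} with $t=1$ gives
\[ -\sum a(n)e^{-n/Y}\le\frac Y{Y'}\sum p(n)e^{-n/Y'}\ll\frac{Y^{3/2}}N, \]
which proves the claim in this range.

Let $J(Y)=\sum_z\max(0,-\ip xz/\ip xx)\,\theta(m(y,z)/Y)$. By \eqref{eq:theta}, the sum to be bounded is at most $J(Y)+\sum p(n)e^{-n/Y}$. Since $\sum a(n)e^{-n/Y_1}=0$, we have $J(Y_1)\ll\sqrt N$. For $Y\le Y_1$ we have $\theta(m/Y)\ll\sqrt{Y/Y_1}\,\theta(m/Y_1)$, so $J(Y)\ll\sqrt Y$.
\end{proof}

Write $L(\tau,s)=\sum\lambda(n)n^{-s}$, so that $|\lambda|\le\sigma_0$. Suppose for the rest of this subsection that $\dim\tau=2$. The mean of $|\operatorname{tr}\tau|$ is $1/2$, $1/2$, $2/3$ for $D_4$, $Q_8$, $S_3$. By Chebotarev's theorem,
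\begin{equation}\label{eq:cheb}
\sum_{\ell\le Y}|\lambda(\ell)|/\ell\le\tfrac23\log\log Y+O(1).
\end{equation}
The next construction follows the Erd\H os--Shiu decomposition of an integer \cite{Shiu}.

\begin{lemma}\label{lem:maj}
There is a non-negative function $\beta(n)=\sum_{e\mid n}b_e$ with the following properties. The $b_e$ are supported on $e\le N^{1/8}$, and $\sum|b_e|\ll N^{1/5}$. We have $\beta(n)\ge|\lambda(n)|$ for $n\le N^3$. Finally,
\[ \hat\beta(t):=\sum_{t\mid e}b_e/e\ll\LL^{-1/4}t^{-1/2}. \]
\end{lemma}
\begin{proof}
Put $\delta=1/100$, $H=N^{1/32}$, $z_1=N^{1/(\delta\log\LL)}$ and $z_0=\LL^{C_0}$, with $C_0$ chosen below. Let $\mathcal E$ consist of the $e\le H^2$ that are either $z_1$-smooth with $e>H$, or $z_0$-smooth with $\sigma_0(e)>\LL^\delta$. For any fixed $C$ and $C'$,
\begin{equation}\label{eq:rankin}
\sum_{e\in\mathcal E}\sigma_0(e)^C/e\ll\LL^{-C'} .
\end{equation}
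Indeed, for the first kind insert the factor $(e/H)^{\alpha/\log z_1}$, which gives $O_\alpha(\LL^{2^C-\alpha\delta/32})$. For the second kind insert $(\sigma_0(e)/\LL^\delta)^\alpha$, which gives $\LL^{-\alpha\delta}(\log\LL)^{O_\alpha(1)}$. Then take $\alpha$ large.

The fundamental lemma of the sieve \cite[Lemma 6.3]{IK} gives weights $\rho_e$, supported on the $e\le H$ with all prime factors in $(z_0,z_1]$, such that
\[
\rho_1=1,\qquad|\rho_e|\le1,\qquad\sum_{e\mid n}\rho_e\ge0,\qquad\sum_e\rho_e/e\ll\log z_0/\log z_1 .
\]
Let $r$ also run over the integers up to $H$ with all prime factors in $(z_0,z_1]$. Put $\beta=\beta_1+\beta_2$, where
\[
\beta_1(n)=\LL^{4\delta}\sum_{re\mid n}|\lambda(r)|\rho_e,\qquad
\beta_2(n)=C\sum_{e\mid n,\ e\le H}\sigma_0(e)^C\sum_{e'\mid n,\ e'\in\mathcal E}1 .
\]

Let $n\le N^3$. If an element of $\mathcal E$ divides $n$, then $\beta_2(n)\ge\sigma_0(n)$. This is Landreau's inequality $\sigma_0(n)\ll\sum_{e\mid n,\,e\le n^{1/96}}\sigma_0(e)^C$ \cite{Lan}. Otherwise write $n=n_0n_1n_2$, with prime factors in $[2,z_0]$, $(z_0,z_1]$ and $(z_1,\infty)$ respectively. Then $n_0n_1\le H$ and $\sigma_0(n_0)\le\LL^\delta$. Also $n_2$ has at most $3\delta\log\LL$ prime factors, counted with multiplicity. Hence $|\lambda(n)|\le\LL^{4\delta}|\lambda(n_1)|\le\beta_1(n)$.

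The coefficients of each $\beta_i$ are supported on $e\le H^3$ and are $O(\LL\sigma_0(e)^{C+2})$. So $\hat\beta_i(t)\ll\LL^{C_1}t^{-3/4}$, with $C_1$ independent of $C_0$. Taking $C_0=4C_1+4$ settles $t>z_0$. For $1<t\le z_0$ we have $\hat\beta_1(t)=0$. By \eqref{eq:cheb},
\[ \hat\beta_1(1)\ll\LL^{4\delta+2/3-1}(\log\LL)^2\ll\LL^{-1/4}. \]
Lastly $0\le\hat\beta_2(t)\le\hat\beta_2(1)\ll\LL^{2^C}\sum_{e\in\mathcal E}\sigma_0(e)^{C+1}/e$. By \eqref{eq:rankin} this is smaller than every power of $1/\LL$, which settles $t\le z_0$.
\end{proof}

\begin{prop}\label{prop:tail}
For $Z\ge1$,
\[ \sum_{n>Z}\frac{|\lambda(n)a(n)|}n\Bigl(1+\frac n{N^2}\Bigr)^{-10}\ll Z^{-1/3}+\LL^{-1/5}. \]
\end{prop}
\begin{proof}
The ranges $n\le N^{7/4}$ and $n\ge N^{9/4}$ are covered by Lemma~\ref{lem:L1} and $\lambda(n)\ll n^{1/100}$. By dyadic summation it remains to show that, for $Y=\kappa N^2$ with $N^{-1/4}\le\kappa\le N^{1/4}$,
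\begin{equation}\label{eq:mid}
\sum_n\beta(n)\bigl(2p(n)-a(n)\bigr)e^{-n/Y}\ll\LL^{-1/5}Y(\kappa^{2/5}+\kappa).
\end{equation}
The term $\mathbf 1_{x\in T_ny}$ of $p(n)$ contributes $O(N^{1/5}\sqrt Y)$. The other term contributes
\[
\ll\kappa\log\LL\sum_n\beta(n)e^{-n/2Y}\ll\kappa\log\LL\,\bigl(Y|\hat\beta(1)|+N^{1/5}\bigr).
\]
Both are acceptable.

For the term in $a(n)$, write $\beta(n)=\sum_{t\le N^{1/8}}\hat\beta(t)c_t(n)$ and apply Lemma~\ref{lem:rel}, with $Y'=t^2/4\pi^2\kappa$. We have $\sum_{T\le t<2T}|c_t(n)|\le2T\sigma_0(n)$. By Lemma~\ref{lem:L1}, $\sum\sigma_0(n)|a(n)|e^{-n/Y'}\ll Y'^{3/5}$ for $Y'\le N$. So, for $T\le N^{1/8}$,
\[
\sum_{T\le t<2T}\Bigl|\sum_nc_t(n)a(n)e^{-n/Y}\Bigr|\ll\frac{Y\kappa}{T^2}\cdot T\cdot\Bigl(\frac{T^2}\kappa\Bigr)^{3/5}=Y\kappa^{2/5}T^{1/5}.
\]
Multiplying by $\LL^{-1/4}T^{-1/2}$ and summing over dyadic $T$ proves \eqref{eq:mid}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:B}}

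Suppose that there are counterexamples for a sequence of primes $N\to\infty$. For $\Pi$ in the polynomial ring $\C[T_\ell:\ell\text{ prime}]$ and large $N$, put
\[ M_N(\Pi)=\ip{\Pi D}D/\ip DD . \]
By \eqref{eq:mum}, the Gram matrix of $\Omega$ is $h(A_\Omega+O(N^{-2}))$. So Proposition~\ref{prop:gap} gives $\ip DD\gg\ip PP\sum|D(x)|^2$. For fixed $\Pi$, the sequence $M_N(\Pi T_n)$ is therefore a bounded linear combination of sequences $a(n)$ as above.

Also $M_N$ is an average of evaluations at the newforms with $D_f\neq0$. It is thus a probability measure on $\prod_\ell[-2\sqrt\ell,2\sqrt\ell]$. Pass to a subsequence with weak limit $M$. Lemma~\ref{lem:L1} gives
\begin{equation}\label{eq:limit}
\sum_{n\le Y}|M(\Pi T_n)|\ll_\Pi\sqrt Y .
\end{equation}
Hence $U(\Pi)=\sum_n\lambda(n)M(\Pi T_n)/n$ converges absolutely. We claim that $U=0$.

\emph{Cases (a), (b), (d).} For $w_f=1$, the function $L(f\otimes\tau,s)$ is entire, with conductor $q^2N^4$, gamma factor $\Gamma_\C(s)^2$ and root number $+1$. It equals $L^{(qN)}(2s-1,\det\tau)\sum\lambda(n)a_n(f)n^{-s}$. So its central value is $2\sum\lambda(n)a_n(f)v_N(n)/n$, where
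\[
v_N(n)=\frac1{2\pi i}\int_{(1)}L^{(qN)}(1+2s,\det\tau)\,\Gamma(1+s)^2\Bigl(\frac{qN^2}{4\pi^2n}\Bigr)^s\frac{ds}s .
\]
For $n\le N^2$, move the contour to $\operatorname{Re}s=-1/4$. If $\det\tau\ne1$, the residue is $L^{(qN)}(1,\det\tau)\asymp1$. Otherwise it is $c_N\log(N^2/n)+O(1)$ with $c_N\asymp1$. For $n>N^2$, move the contour to the right. In both cases $v_N(n)/v_N(1)$ is $O((1+n/N^2)^{-10})$, and it tends to $1$ for fixed $n$. By \eqref{eq:van},
\[ \sum_n\frac{\lambda(n)M_N(\Pi T_n)}n\,\frac{v_N(n)}{v_N(1)}=0 . \]
Proposition~\ref{prop:tail} lets us pass to the limit, and we get $U(\Pi)=0$.

\emph{Case (c).} Here $\lambda=\chi$ is not real, and for $w_f=1$
\[
L(f\otimes\chi,1)=\sum_n\bigl(\chi(n)+\omega_N\bar\chi(n)\bigr)a_n(f)n^{-1}e^{-n/Y_0},
\]
with $|\omega_N|=1$ and $\omega_N$ independent of $f$. We may assume $\omega_N\to\omega$. Define $U'$ like $U$, with $\bar\chi$ in place of $\chi$. By \eqref{eq:van} and Lemma~\ref{lem:L1}, $U+\omega U'=0$.

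The relation $T_\ell T_n=T_{\ell n}+\ell T_{n/\ell}$ gives
\[
U(T_\ell\Pi)=\chi(\ell)U(\Pi)+O(E_\ell),\qquad E_\ell=\sum_n|M(\Pi T_{\ell n})|/n,
\]
and likewise for $U'$. By \eqref{eq:limit}, $\sum_\ell E_\ell\ell^{-3/4}$ converges. So $E_\ell\to0$ along a sequence of primes on which $\chi$ takes a fixed non-real value $\zeta$. This gives $\zeta U+\omega\bar\zeta U'=0$, and hence $U=0$.

\emph{Conclusion.} On $[-2\sqrt\ell,2\sqrt\ell]$, the series $\sum_i\lambda(\ell^i)T_{\ell^i}\ell^{-i}$ converges uniformly to a non-zero constant times the Euler factor at $\ell$ of $L(f\otimes\tau,1)$. Its inverse is therefore a polynomial in $T_\ell$. Let $\Pi_z$ be the product of these inverses over $\ell\le z$. By \eqref{eq:limit} with $\Pi=1$,
\[
0=U(\Pi_z)=\sum_{\ell\mid n\Rightarrow\ell>z}\frac{\lambda(n)M(T_n)}n=1+O(z^{-1/3}).
\]
This is false for large $z$. \qed

\section{The example of quartic fields}\label{sec:ex}

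\begin{cor}
Let $K$ be a quartic field with a quadratic subfield. If $K$ is the residue field of a point of $X_\ns^+(N)$ for infinitely many primes $N$, then $K$ is real biquadratic or has exactly two real embeddings. If $K$ is a quartic CM field with real quadratic subfield $F$, then $X_\ns^+(N)(K)=X_\ns^+(N)(F)$ for all large $N$.
\end{cor}
\begin{proof}
Theorem~\ref{thm:A} excludes the fields that contain an imaginary quadratic field, and Theorem~\ref{thm:B}(c) excludes the cyclic ones. A remaining Galois field is real biquadratic. A remaining non-Galois field is a quadratic extension of a real quadratic field. Theorem~\ref{thm:B}(a) excludes it unless it has exactly two real embeddings. For the last assertion, apply the two theorems to the subfields of $K$ not contained in $F$.
\end{proof}

Both surviving types occur. The singular moduli of discriminant $-84$ generate a real biquadratic field, and a singular modulus of discriminant $-39$ generates a quartic field with two real embeddings. Each gives a Heegner point on $X_\ns^+(N)$ whenever $N$ is inert in the corresponding order.

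\begin{thebibliography}{99}
\bibitem{BDMTV} J. Balakrishnan, N. Dogra, J. S. M\"uller, J. Tuitman, J. Vonk, Explicit Chabauty--Kim for the split Cartan modular curve of level 13, \emph{Ann. of Math.} 189 (2019).
\bibitem{BP} Yu. Bilu, P. Parent, Serre's uniformity problem in the split Cartan case, \emph{Ann. of Math.} 173 (2011).
\bibitem{Chen} I. Chen, The Jacobians of non-split Cartan modular curves, \emph{Proc. London Math. Soc.} 77 (1998).
\bibitem{dSE} B. de Smit, B. Edixhoven, Sur un r\'esultat d'Imin Chen, \emph{Math. Res. Lett.} 7 (2000).
\bibitem{DLF} N. Dogra, S. Le Fourn, Quadratic Chabauty for modular curves and modular forms of rank one, arXiv:1906.08751.
\bibitem{Ell} J. Ellenberg, Galois representations attached to $\Q$-curves and the generalized Fermat equation $A^4+B^2=C^p$, \emph{Amer. J. Math.} 126 (2004).
\bibitem{HLLMP} S. Hashimoto, G. M. Lido, D. Lombardo, N. Mascot, P. Parent, Equationless quadratic Chabauty for non-split Cartan modular curves, arXiv:2608.10919.
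\bibitem{IK} H. Iwaniec, E. Kowalski, \emph{Analytic Number Theory}, AMS, 2004.
\bibitem{JPSS} H. Jacquet, I. Piatetski-Shapiro, J. Shalika, Rel\`evement cubique non normal, \emph{C. R. Acad. Sci. Paris} 292 (1981).
\bibitem{Jaswal} M. Jaswal, The rational points of the non-split Cartan modular curve of level 121, arXiv:2611.25183.
\bibitem{Kato} K. Kato, $p$-adic Hodge theory and values of zeta functions of modular forms, \emph{Ast\'erisque} 295 (2004).
\bibitem{KM} N. Katz, B. Mazur, \emph{Arithmetic Moduli of Elliptic Curves}, Princeton, 1985.
\bibitem{Lan} B. Landreau, A new proof of a theorem of van der Corput, \emph{Bull. London Math. Soc.} 21 (1989).
\bibitem{LF} S. Le Fourn, Surjectivity of Galois representations associated with quadratic $\Q$-curves, \emph{Math. Ann.} 365 (2016).
\bibitem{Mazur} B. Mazur, Modular curves and the Eisenstein ideal, \emph{Publ. Math. IH\'ES} 47 (1977).
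\bibitem{MR} P. Michaud-Rodgers, Quadratic points on non-split Cartan modular curves, arXiv:2011.00590.
\bibitem{Mum} D. Mumford, A remark on Mordell's conjecture, \emph{Amer. J. Math.} 87 (1965).
\bibitem{Nek} J. Nekov\'a\v r, Level raising and anticyclotomic Selmer groups for Hilbert modular forms of weight two, \emph{Canad. J. Math.} 64 (2012).
\bibitem{Parent} P. Parent, with an appendix by P. Autissier, Heights on square of modular curves, arXiv:1606.09553.
\bibitem{Serre} J.-P. Serre, Propri\'et\'es galoisiennes des points d'ordre fini des courbes elliptiques, \emph{Invent. Math.} 15 (1972).
\bibitem{Shiu} P. Shiu, A Brun--Titchmarsh theorem for multiplicative functions, \emph{J. Reine Angew. Math.} 313 (1980).
\bibitem{Thu} A. Thuillier, \emph{Th\'eorie du potentiel sur les courbes en g\'eom\'etrie analytique non archim\'edienne}, thesis, Rennes, 2005.
\bibitem{Turcas} G. C. Turcas, On Serre's uniformity question and the Bombieri--Lang conjecture, arXiv:2612.13015.
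\bibitem{Zhang} S. Zhang, Heights of Heegner points on Shimura curves, \emph{Ann. of Math.} 153 (2001).
\end{thebibliography}
\end{document}
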